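\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Dom}{Dom}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inner}[1]{\langle#1\rangle}
\newcommand{\dd}{\,\mathrm d}

\title[Log--Sobolev inequalities on Coxeter and Dyer groups]{Sharp logarithmic Sobolev inequalities on Coxeter and Dyer groups by a lowering deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the word-length semigroup of every Coxeter group and every right-angled Artin group satisfies the logarithmic Sobolev inequality with the optimal constant $2$. More generally, this holds for a Dyer group if and only if no standard generator has order $3$. Optimal hypercontractivity follows in the full range of exponents. The inequality holds with operator coefficients, and it contains the theorem of Xie--Zhang and Yao for free groups. The main tool is a deformation that shortens words while asymptotically preserving distributions.
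\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a group with a nonempty countable generating set $S$, and let $|g|$ be the word length with respect to $S\cup S^{-1}$. The left translations $\lambda_g$ generate the group von Neumann algebra $\mathcal L(G)$, whose canonical trace is denoted by $\tau$. Put
\[
 A\lambda_g=|g|\lambda_g,\qquad P_t=e^{-tA},
\]
and, for $x\in L_2(\mathcal L(G),\tau)$,
\[
 H(x)=\Ent_\tau(|x|^2)=\tau(|x|^2\log|x|^2)-\norm x_2^2\log\norm x_2^2\in[0,\infty].
\]
The pair $(G,S)$ is a \emph{Dyer system} \cite{Dye90,PS23} if $G$ has the presentation with generators $S$ and relations
\[
 s^{f(s)}=e,\qquad
 \underbrace{sts\cdots}_{m(s,t)}=\underbrace{tst\cdots}_{m(s,t)}\quad(s\ne t).
\]
Here $f(s)$ and $m(s,t)=m(t,s)$ lie in $\{2,3,\ldots,\infty\}$, the value $\infty$ means that there is no relation, and $m(s,t)\in\{2,\infty\}$ unless $f(s)=f(t)=2$. Coxeter groups are the case $f\equiv2$. Graph products of cyclic groups are the case $m\in\{2,\infty\}$, and they include right-angled Artin groups and free groups. Our main result decides the sharp logarithmic Sobolev inequality (LSI) for the whole class.

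\begin{theorem}\label{thm:LSI}
Let $(G,S)$ be a Dyer system. The inequality
\begin{equation}\label{eq:LSI}
 \Ent_\tau(|x|^2)\le2\norm{A^{1/2}x}_2^2,\qquad x\in\Dom(A^{1/2}),
\end{equation}
holds if and only if no $s\in S$ has order $3$. In that case the constant $2$ is optimal, and for $1<p\le q<\infty$,
\begin{equation}\label{eq:HC}
 \norm{P_t:L_p\to L_q}\le1\quad\Longleftrightarrow\quad t\ge\frac12\log\frac{q-1}{p-1}.
\end{equation}
\end{theorem}

For free groups, Theorem~\ref{thm:LSI} is due to Xie and Zhang~\cite{XZ26b}, who also treat free products of copies of $\mathbb Z$ and $\mathbb Z_2$. Yao~\cite{Yao26b} gave a variational proof. Free products of $\mathbb Z_2$ were settled earlier in~\cite{JPPPR15}, and the cyclic groups $\mathbb Z_n$, $n\ge4$, in~\cite{Yao26a,XZ26a}. In~\cite{Yao26c}, Yao obtained the sharp LSI for crossed products by these cyclic groups and by $\mathbb Z$, including quantum tori. For infinite Coxeter groups, non-sharp hypercontractive estimates appear in~\cite{JPPP17}. Wirth~\cite{Wir26} proved sharp curvature bounds for all Coxeter groups, but these bounds do not imply \eqref{eq:LSI}; see Remark~\ref{rem:cubes}. We know of no earlier proof of \eqref{eq:LSI} for all Coxeter groups, or even for all symmetric groups.

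The proofs in~\cite{XZ26b,Yao26b} bound a third moment by a fixed algebraic expression in the energies. Such bounds fail on $\mathbb Z_2^n$ for large $n$, so a different argument is needed. We prove a stronger statement, with operator coefficients.

\begin{theorem}\label{thm:operator}
Let $\mathcal N$ be a von Neumann algebra with a faithful normal tracial state, and let $X=\sum_gx_g\otimes\lambda_g$ be a finite sum with $x_g\in\mathcal N$ and $g\in G$.
\begin{enumerate}
\item[(a)] If $(G,S)$ is a Coxeter system and $2\le q<\infty$, then
\begin{equation}\label{eq:Lq}
 \norm X_q^2\le\sum_g(q-1)^{|g|}\norm{x_g}_q^2.
\end{equation}
\item[(b)] If $(G,S)$ is a Dyer system with no generator of order $3$, then
\begin{equation}\label{eq:graded}
 H(X)\le\sum_gH(x_g)+2\sum_g|g|\,\norm{x_g}_2^2.
\end{equation}
\end{enumerate}
\end{theorem}

Part (a) is proved by a \textbf{lowering deformation}. Attach a random sign $\varepsilon_\beta$ to each root $\beta$, and replace $\lambda_w$ by
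\[
 \sqrt{1-\theta^2|w|}\,\lambda_w+\theta\sum_{\beta}\varepsilon_\beta\lambda_{s_\beta w},
\]
where $\beta$ runs over the inversions of $w$ and $W=G$ permutes the signs. This changes the moments of $X$ only by $O(\theta^3)$. The new words $s_\beta w$ are shorter than $w$, and the signs can be absorbed into the coefficients. By the Ball--Carlen--Lieb inequality~\cite{BCL94}, the right side of \eqref{eq:Lq} does not increase. After many steps only the coefficient at $e$ survives, and there \eqref{eq:Lq} is trivial. Combining that inequality with a limit in moments follows the tradition of~\cite{CL93,Bia97,JPPPR15}. The deformation is a variant of the Gaussian deformation attached to a cocycle (see~\cite{PS12}); the new ingredient is the reflection $s_\beta$ that multiplies each sign.

Part (b) follows by splitting off the generators that are not involutions. This requires \eqref{eq:graded} for cyclic groups, which Yao~\cite{Yao26c} proved for positive elements. Our induction produces elements that are not self-adjoint, so we adapt his resolvent method to cover them.

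Section~\ref{sec:prelim} collects the standard facts we use, and Section~\ref{sec:coxeter} proves Theorem~\ref{thm:operator}(a). In Section~\ref{sec:dyer} we deduce Theorems~\ref{thm:operator}(b) and~\ref{thm:LSI} from the cyclic estimate, and we discuss the limits of the result. The cyclic estimate is proved in Section~\ref{sec:cyclic}.

\section{Preliminaries}\label{sec:prelim}
Every von Neumann algebra below carries a faithful normal tracial state $\tau$, and tensor products carry the product trace. We write $\norm x_q=\tau(|x|^q)^{1/q}$ and $\inner{x,y}_2=\tau(x^*y)$.

\subsection*{Entropy}
The functional $H$ is defined as above on any such algebra. It depends only on the distribution of $|x|$. It satisfies $H(x^*)=H(x)$ and $H(cxu)=|c|^2H(x)$ for scalars $c$ and unitaries $u$, and it vanishes on multiples of unitaries. For bounded $x$,
\begin{equation}\label{eq:derivative}
 \frac{\mathrm d}{\mathrm dq}\Big|_{q=2}\norm x_q^2=\frac12H(x).
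\end{equation}
The Gibbs formula $H(x)=\sup\{\tau(|x|^2h):h=h^*\text{ bounded},\ \tau(e^h)\le1\}$ shows that $H$ is lower semicontinuous on $L_2$.

\subsection*{Absorption}
Suppose that $(\mathcal M_g)_{g\in G}$ are subspaces of $\mathcal M$ with $\mathcal M_g\mathcal M_h\subset\mathcal M_{gh}$ and $\mathcal M_g^*=\mathcal M_{g^{-1}}$, and that $\tau$ vanishes on $\mathcal M_g$ for $g\ne e$. For finitely many $y_g\in\mathcal M_g$,
\begin{equation}\label{eq:absorption}
 \Bigl|\sum_gy_g\Bigr|\quad\text{and}\quad\Bigl|\sum_gy_g\otimes\lambda_g\Bigr|
 \quad\text{have the same distribution.}
\end{equation}
Indeed, their even moments agree term by term. This is Fell's absorption principle.

\subsection*{Uniform smoothness}
For $2\le q<\infty$ and $a,b\in L_q$,
\[
 \Bigl(\frac{\norm{a+b}_q^q+\norm{a-b}_q^q}2\Bigr)^{2/q}\le\norm a_q^2+(q-1)\norm b_q^2.
\]
This is due to Ball, Carlen and Lieb~\cite{BCL94} for Schatten classes; see~\cite{RX16} for general von Neumann algebras. If $\varepsilon_1,\ldots,\varepsilon_k$ are independent uniform signs, induction on $k$ gives
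\begin{equation}\label{eq:BCL}
 \Bigl\|a\otimes1+\sum_jb_j\otimes\varepsilon_j\Bigr\|_q^2\le\norm a_q^2+(q-1)\sum_j\norm{b_j}_q^2.
\end{equation}

\subsection*{Markov semigroups}
If the word length is conditionally negative definite, Schoenberg's theorem makes $P_t$ a symmetric semigroup of unital completely positive maps. For such a semigroup, \eqref{eq:LSI} implies $\norm{P_t:L_p\to L_q}\le1$ whenever $1<p\le q<\infty$ and $e^{2t}\ge(q-1)/(p-1)$. This is the tracial form of Gross's theorem; see \cite{Gro75,OZ99}, and \cite{RX16} for the reduction to positive elements.

\subsection*{Cyclic groups}
For $C=\mathbb Z_n$ or $\mathbb Z$, let $\ell$ be the word length for the generator $1$. Let $\pi$ be the translation representation on $\ell_2(C)$. For $C=\mathbb Z$, put $c(k)=1_{I+k}-1_I$ with $I=[0,\infty)$. For $C=\mathbb Z_n$, put $c(k)=2^{-1/2}(1_{I+k}-1_I)$, where $I$ is an arc of $\lfloor n/2\rfloor$ points. In both cases
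\begin{equation}\label{eq:cyclic-cocycle}
 c(k+l)=c(k)+\pi(k)c(l),\qquad\norm{c(k)}^2=\ell(k).
\end{equation}
In particular, $\ell$ is conditionally negative definite.

\section{A lowering deformation for Coxeter groups}\label{sec:coxeter}
Let $(W,S)$ be a Coxeter system. A finite sum $X$ involves finitely many generators, so by passing to a standard parabolic subgroup we may assume that $S$ is finite. Fix $d\ge1$ such that $X$ is supported in the finite set $F=\{w:|w|\le d\}$.

\subsection{Signs indexed by roots}
Let $\Phi=\Phi^+\sqcup(-\Phi^+)$ be the root system, and let $s_\beta=s_{-\beta}$ be the reflection in $\beta\in\Phi$. The inversion set of $w$ is $N(w)=\Phi^+\cap w(-\Phi^+)$. We use the following facts \cite[Sections~5.6--5.7]{Hum90}:
\begin{equation}\label{eq:roots}
 \begin{gathered}
 s_\beta\beta=-\beta,\qquad ws_\beta w^{-1}=s_{w\beta},\qquad \#N(w)=|w|,\\
 |s_\beta w|\le|w|-1\quad\text{for }\beta\in N(w).
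 \end{gathered}
\end{equation}
Let $V$ be the real inner product space with orthonormal basis $(e_\beta)_{\beta\in\Phi^+}$, and put $e_{-\beta}=-e_\beta$. The group acts isometrically on $V$ by $we_\beta=e_{w\beta}$. Set $b(w)=\sum_{\beta\in N(w)}e_\beta$. Formally $2b(w)=\varrho-w\varrho$ with $\varrho=\sum_{\beta\in\Phi^+}e_\beta$, so that, as in~\cite{BJS88},
\begin{equation}\label{eq:cocycle}
 b(vw)=b(v)+vb(w),\qquad\norm{b(w)}^2=|w|.
\end{equation}

Let $(\varepsilon_\beta)_{\beta\in\Phi^+}$ be the coordinate signs on $\Omega=\{\pm1\}^{\Phi^+}$, with the uniform measure, and put $\varepsilon_{-\beta}=-\varepsilon_\beta$. The rule $\varepsilon_\beta\mapsto\varepsilon_{w\beta}$ defines a measure-preserving action of $W$. Form the crossed product $\mathcal R=L_\infty(\Omega)\rtimes W$, with unitaries $u_w$ satisfying $u_w\varepsilon_\beta u_w^*=\varepsilon_{w\beta}$. The map $E(fu_w)=(\int f)u_w$ is the trace-preserving conditional expectation onto the algebra generated by the $u_w$, and $\tau(u_w)=\delta_{w,e}$.

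Define a real linear map $Z:V\to\mathcal R$ by
\[
 Z(e_\beta)=\varepsilon_\beta u_{s_\beta},\qquad\beta\in\Phi.
\]
This is consistent, because both sides are odd in $\beta$. For $\xi,\eta\in V$,
\begin{equation}\label{eq:Z}
 \begin{gathered}
 u_wZ(\xi)u_w^*=Z(w\xi),\qquad Z(\xi)^*=-Z(\xi),\\
 E(Z(\xi))=0,\qquad E(Z(\xi)Z(\eta))=-\inner{\xi,\eta}\mathbf1.
 \end{gathered}
\end{equation}
The first three identities follow at once from \eqref{eq:roots}. For the last, take $\beta,\gamma\in\Phi^+$ and write
\[
 Z(e_\beta)Z(e_\gamma)=\varepsilon_\beta\varepsilon_{s_\beta\gamma}u_{s_\beta s_\gamma}.
\]
The product of signs has mean zero unless $s_\beta\gamma=\pm\beta$, that is, unless $\gamma=\beta$. In that case the right side equals $-\mathbf1$.

For $0<\theta\le d^{-1/2}$ and $w\in F$, put
\begin{equation}\label{eq:phi}
 \begin{aligned}
 \phi_\theta(w)&=\Bigl(\sqrt{1-\theta^2|w|}+\theta Z(b(w))\Bigr)u_w\\
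 &=\sqrt{1-\theta^2|w|}\,u_w+\theta\sum_{\beta\in N(w)}\varepsilon_\beta u_{s_\beta w}.
 \end{aligned}
\end{equation}
Since $b(w^{-1})=-w^{-1}b(w)$, the identities \eqref{eq:Z} give $\phi_\theta(w)^*=\phi_\theta(w^{-1})$.

\begin{lemma}[Moments to second order]\label{lem:moments}
For each $k\ge1$ there is a constant $C_{k,d}$ such that, for all $w_1,\ldots,w_k\in F$ and $0<\theta\le d^{-1/2}$,
\[
 \bigl|\tau\bigl(\phi_\theta(w_1)\cdots\phi_\theta(w_k)\bigr)-\tau(\lambda_{w_1}\cdots\lambda_{w_k})\bigr|\le C_{k,d}\,\theta^3.
\]
\end{lemma}

\begin{proof}
Put $w=w_1\cdots w_k$ and $\xi_i=w_1\cdots w_{i-1}b(w_i)$. By \eqref{eq:cocycle}, $\sum_i\xi_i=b(w)$ and $\norm{\xi_i}^2=|w_i|$. Moving the unitaries to the right gives
\[
 \phi_\theta(w_1)\cdots\phi_\theta(w_k)
 =\prod_{i=1}^k\Bigl(\sqrt{1-\theta^2\norm{\xi_i}^2}+\theta Z(\xi_i)\Bigr)\,u_w.
\]
We have $\norm{Z(\xi_i)}_\infty\le d$. Expand in $\theta$ and apply $E$. By \eqref{eq:Z}, up to an error $O_{k,d}(\theta^3)$ in operator norm, the result is
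\[
 \Bigl(1-\frac{\theta^2}2\sum_i\norm{\xi_i}^2-\theta^2\sum_{i<j}\inner{\xi_i,\xi_j}\Bigr)u_w
 =\Bigl(1-\frac{\theta^2}2|w|\Bigr)u_w.
\]
The trace of this element is $\delta_{w,e}$.
\end{proof}

\subsection{The lowering step}
For a family $\mathbf x=(x_w)_{w\in F}$ in $\mathcal N$, write $X(\mathbf x)=\sum_wx_w\otimes\lambda_w$. Define a new family $\mathbf x'=(x'_v)_{v\in F}$ in $\mathcal N\bar\otimes\mathcal R$ by
\begin{equation}\label{eq:step}
 x'_v=\Biggl(\sqrt{1-\theta^2|v|}\;x_v\otimes1
 +\theta\sum_{\substack{w\in F,\ \beta\in N(w)\\s_\beta w=v}}x_w\otimes\varepsilon_\beta\Biggr)(1\otimes u_v).
\end{equation}
Then $X(\mathbf x')=\sum_vx'_v\otimes\lambda_v$ is again an element of the kind considered in Theorem~\ref{thm:operator}. Its coefficient algebra is $\mathcal N\bar\otimes\mathcal R$, and the $\lambda_v$ lie in a new copy of $\mathcal L(W)$. The step can therefore be repeated.

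\begin{lemma}[One step]\label{lem:step}
For every even integer $k\ge2$,
\begin{equation}\label{eq:step-moments}
 \bigl|\norm{X(\mathbf x')}_k^k-\norm{X(\mathbf x)}_k^k\bigr|
 \le C_{k,d}\,\theta^3\Bigl(\sum_w\norm{x_w}_k\Bigr)^k.
\end{equation}
For every $2\le q<\infty$ and every weight $\omega:F\to[0,\infty)$,
\begin{equation}\label{eq:step-weights}
 \sum_v\omega(v)\norm{x'_v}_q^2
 \le\sum_w\Bigl(\omega(w)+\theta^2\!\sum_{\beta\in N(w)}\!\bigl[(q-1)\omega(s_\beta w)-\omega(w)\bigr]\Bigr)\norm{x_w}_q^2.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:roots}, $s_\beta w\in F$ whenever $w\in F$ and $\beta\in N(w)$. Hence \eqref{eq:phi} gives
\[
 \sum_vx'_v=\sum_wx_w\otimes\phi_\theta(w).
\]
Apply \eqref{eq:absorption} with $\mathcal M_v=(\mathcal N\bar\otimes L_\infty(\Omega))(1\otimes u_v)$. It shows that $X(\mathbf x')$ has the same $L_k$ norm as this sum. Thus
\[
 \norm{X(\mathbf x')}_k^k=\sum_{w_1,\ldots,w_k\in F}\tau(x_{w_1}^*x_{w_2}\cdots x_{w_{k-1}}^*x_{w_k})\,
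 \tau\bigl(\phi_\theta(w_1^{-1})\phi_\theta(w_2)\cdots\phi_\theta(w_k)\bigr).
\]
The same expansion with $\lambda$ in place of $\phi_\theta$ gives $\norm{X(\mathbf x)}_k^k$. Lemma~\ref{lem:moments} and H\"older's inequality prove \eqref{eq:step-moments}.

For fixed $v$, the root $\beta$ in \eqref{eq:step} determines $w=s_\beta v$. The signs in that sum are therefore indexed by distinct positive roots, and they are independent. The unitary $1\otimes u_v$ does not affect the norm, so \eqref{eq:BCL} gives
\[
 \norm{x'_v}_q^2\le(1-\theta^2|v|)\norm{x_v}_q^2
 +(q-1)\theta^2\sum_{\substack{w\in F,\ \beta\in N(w)\\s_\beta w=v}}\norm{x_w}_q^2.
\]
Multiply by $\omega(v)$, sum over $v$, and use $\#N(w)=|w|$ to obtain \eqref{eq:step-weights}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:operator}(a)]
For $2\le q<\infty$, put
\[
 B_q(\mathbf x)=\sum_w(q-1)^{|w|}\norm{x_w}_q^2,\qquad
 D_q(\mathbf x)=\sum_{w\ne e}(2q-2)^{|w|}\norm{x_w}_q^2.
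\]
Since $|s_\beta w|\le|w|-1$, each square bracket in \eqref{eq:step-weights} is nonpositive for the weight of $B_q$. For the weight of $D_q$, which vanishes at $e$, each bracket is at most $-\omega(w)/2$. Hence, for all $q$ simultaneously,
\begin{equation}\label{eq:monotone}
 B_q(\mathbf x')\le B_q(\mathbf x),\qquad D_q(\mathbf x')\le(1-\theta^2/2)D_q(\mathbf x).
\end{equation}

For large $n$, perform $n$ steps with $\theta=n^{-2/5}$, starting from the coefficients $\mathbf x$ of $X$. Call the resulting family $\mathbf y^{(n)}$, and put $X_n=X(\mathbf y^{(n)})$. Note that $n\theta^3\to0$ and $n\theta^2\to\infty$.

Fix an even $k$. By \eqref{eq:monotone} with exponent $k$, the sum of the $L_k$ norms of the coefficients is at most $(\#F\cdot B_k(\mathbf x))^{1/2}$ at every step. Summing \eqref{eq:step-moments} over the steps gives
\[
 \norm{X_n}_k^k=\norm X_k^k+O(n\theta^3)\longrightarrow\norm X_k^k.
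\]
The distribution of $|X|^2$ has compact support, so it is determined by its moments. The distributions of $|X_n|^2$ therefore converge weakly to it. In particular, $\norm X_q\le\liminf_n\norm{X_n}_q$ for every $q\geq2$.

On the other hand, the triangle inequality and \eqref{eq:monotone} give
\[
 \norm{X_n}_q\le\norm{y_e^{(n)}}_q+\sum_{w\ne e}\norm{y_w^{(n)}}_q
 \le B_q(\mathbf x)^{1/2}+\bigl(\#F\,e^{-n\theta^2/2}D_q(\mathbf x)\bigr)^{1/2}.
\]
The last term tends to zero, which proves \eqref{eq:Lq}.
\end{proof}

\begin{remark}[Smaller weights]
Starting at $w$, repeatedly replace the current element $v$ by $s_\beta v$, with $\beta$ uniform in $N(v)$. Let $T_w\le|w|$ be the number of moves needed to reach $e$. For $\omega(w)=\mathbb E(q-1)^{T_w}$, the inner sum in \eqref{eq:step-weights} vanishes. The same proof thus gives \eqref{eq:Lq} with $\omega(w)$ in place of $(q-1)^{|w|}$. By \eqref{eq:derivative}, inequality \eqref{eq:graded} holds for Coxeter groups with $\mathbb ET_w$ in place of $|w|$.
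\end{remark}

\section{The Dyer-group setting and reduction}\label{sec:dyer}
Let $(G,S)$ be a Dyer system. Let $W$ be the Coxeter group on $S_2=\{s:f(s)=2\}$, with the labels $m(s,t)$. Sending the generators outside $S_2$ to $e$ respects the relations, so $W$ is a retract of $G$. If $f(s)>2$, the exponent sum of $s$ is a homomorphism onto the cyclic group of order $f(s)$. In particular, every $s\in S$ has order exactly $f(s)$.

\subsection{The word length}
The next lemma is needed only for \eqref{eq:HC}. It rests on Dyer's reflection cocycle \cite{Dye90,PS23}.

\begin{lemma}\label{lem:cnd}
The word length of a Dyer system is conditionally negative definite.
\end{lemma}

\begin{proof}
Let $R$ be the set of conjugates of generators. For $\rho\in R$, let $C_\rho$ be the cyclic group of the same order as $\rho$, written additively with generator $[\rho]$. The group $G$ acts on $\bigoplus_\rho C_\rho$ by conjugating the index. To a word $s_1^{\epsilon_1}\cdots s_k^{\epsilon_k}$ with $\epsilon_i=\pm1$ and prefixes $g_i$, associate
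\[
 \sum_i\epsilon_i[\rho_i],\qquad\rho_i=g_{i-1}s_ig_{i-1}^{-1}.
\]
This sum vanishes on $ss^{-1}$, on $s^{f(s)}$, and on the commutation relators. It also vanishes on the relator $(st)^{m}$ for involutions $s,t$ with $m=m(s,t)$, because there $\rho_{i+m}=\rho_i$. It therefore defines a map $\kappa$ on $G$ with $\kappa(gh)=\kappa(g)+g\kappa(h)$.

Take a geodesic word for $g$. If $i<j$ and $\rho_i=\rho_j$, then
\[
 g_{j-1}s_j^{\epsilon_j}=g_{i-1}s_i^{\epsilon_j}g_{i-1}^{-1}g_{j-1}.
\]
So we may delete the $j$th letter and insert $s_i^{\epsilon_j}$ before the $i$th, without changing the later prefixes. For fixed $\rho$, this gathers all letters with $\rho_j=\rho$ into one block of letters $s_i^{\pm1}$, with exponent sum $\kappa(g)_\rho$. The word is still geodesic, so the block has $\ell(\kappa(g)_\rho)$ letters. Summing over $\rho$ gives $|g|=\sum_\rho\ell(\kappa(g)_\rho)$. Hence
\[
 |g^{-1}h|=\sum_\rho\ell\bigl(\kappa(h)_\rho-\kappa(g)_\rho\bigr),
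\]
and the claim follows from \eqref{eq:cyclic-cocycle}.
\end{proof}

\subsection{Reduction to Coxeter groups}

\begin{lemma}[Cyclic estimate]\label{lem:cyclic}
Let $C=\mathbb Z$, or $C=\mathbb Z_n$ with $n\ge4$. For every finite sum $x=\sum_{k\in C}x_k\otimes\lambda_k$ with $x_k\in\mathcal N$,
\[
 H(x)\le\sum_kH(x_k)+2\sum_k\ell(k)\norm{x_k}_2^2.
\]
\end{lemma}

We postpone the proof to Section~\ref{sec:cyclic} and first derive the main results.

\begin{proof}[Proof of Theorem~\ref{thm:operator}(b)]
For each $g$ in the support of $X$, choose a word in $S\cup S^{-1}$ representing $g$, and let $L(g)$ be its length. We prove \eqref{eq:graded} with $L(g)$ in place of $|g|$; choosing geodesic words then gives the theorem. Let $\nu$ be the total number of letters in the chosen words that are not involutions. We use induction on $\nu$, for all Dyer systems without generators of order $3$ at once.

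If $\nu=0$, then $X$ is supported in the Coxeter group $W$, where each $g$ has length at most $L(g)$. The two sides of \eqref{eq:Lq} agree at $q=2$. Differentiating there with \eqref{eq:derivative} gives the claim.

If $\nu>0$, choose a generator $s$ with $f(s)\ge4$ that occurs in the words. Let $C$ be the cyclic group of order $f(s)$, and let $\chi:G\to C$ be the exponent sum of $s$. Split $S\setminus\{s\}$ into
\[
 S_{\mathrm c}=\{t:m(s,t)=2\},\qquad S_{\mathrm f}=\{t:m(s,t)=\infty\}.
\]
We define a Dyer system $(G',S')$ with $S'=S_{\mathrm c}\sqcup(S_{\mathrm f}\times C)$. Write $t_k=(t,k)$ for $t\in S_{\mathrm f}$, and $t_k=t$ for $t\in S_{\mathrm c}$. Set
\[
 f(t_k)=f(t),\qquad m(t_k,t'_k)=m(t,t'),
\]
and let all remaining labels be $\infty$. No generator of $G'$ has order $3$.

The group $C$ acts on $G'$ by shifting the index. Comparing presentations shows that $t_k\mapsto s^kts^{-k}$ and $C\ni k\mapsto s^k$ define an isomorphism $G'\rtimes C\to G$. Its inverse is given by $t\mapsto t_0$ and $s\mapsto1\in C$. Thus $G'=\ker\chi$.

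Write $g=g's^{\chi(g)}$. Delete the letters $s^{\pm1}$ from the word for $g$, and index each remaining letter by the exponent sum of $s$ before it. The result is a word for $g'$ in $S'\cup S'^{-1}$, whose length $L'(g')$ satisfies
\begin{equation}\label{eq:budget}
 \ell(\chi(g))+L'(g')\le L(g).
\end{equation}
Put $X_k=\sum_{\chi(g)=k}x_g\otimes\lambda_g$. By \eqref{eq:absorption} and Lemma~\ref{lem:cyclic}, with coefficient algebra $\mathcal N\bar\otimes\mathcal L(G)$,
\[
 H(X)=H\Bigl(\sum_kX_k\otimes\lambda_k\Bigr)\le\sum_kH(X_k)+2\sum_g\ell(\chi(g))\norm{x_g}_2^2.
\]
The element $X_k(1\otimes\lambda_{s^{-k}})=\sum_{\chi(g)=k}x_g\otimes\lambda_{g'}$ is supported in $G'$ and has entropy $H(X_k)$. Its words contain fewer than $\nu$ letters that are not involutions. By induction,
\[
 H(X_k)\le\sum_{\chi(g)=k}\bigl(H(x_g)+2L'(g')\norm{x_g}_2^2\bigr).
\]
Sum over $k$ and use \eqref{eq:budget}.
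\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LSI}]
Suppose that no generator has order $3$. Theorem~\ref{thm:operator}(b) with $\mathcal N=\mathbb C$ gives \eqref{eq:LSI} for finite Fourier sums. These are dense in $\Dom(A^{1/2})$ for the form norm, and $H$ is lower semicontinuous, so \eqref{eq:LSI} holds in general. Lemma~\ref{lem:cnd} and Gross's theorem give the sufficiency of the time bound in \eqref{eq:HC}.

For sharpness, fix $s\in S$ and put $h=\lambda_s+\lambda_s^*$, so that $\tau(h)=0$ and $Ah=h$. As $\delta\to0$,
\begin{align*}
 H(\mathbf1+\delta h)&=2\delta^2\norm h_2^2+O(\delta^3),\\
 \norm{\mathbf1+\delta h}_r^2&=1+(r-1)\delta^2\norm h_2^2+O(\delta^3).
\end{align*}
The first expansion shows that $2$ cannot be lowered. The second, with $r=p$ and $r=q$, shows that contractivity forces $(q-1)e^{-2t}\le p-1$.

Finally, suppose that $s$ has order $3$. The element $x=(4\cdot\mathbf1+h)/3$ takes the values $2$ and $1$ with probabilities $1/3$ and $2/3$. Then $H(x)=\frac23\log2$ and $\norm{A^{1/2}x}_2^2=\frac29$. The ratio is $3\log2>2$, so \eqref{eq:LSI} fails. This obstruction is well known; see~\cite{JPPP17,XZ26b}.
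\end{proof}

\begin{remark}[Twisted algebras]
Let $G$ be as in Theorem~\ref{thm:operator}(b), and let $\sigma$ be a scalar $2$-cocycle on $G$. Apply \eqref{eq:absorption} and \eqref{eq:graded} to the coefficients $\widehat x(g)\lambda_g^\sigma$, which have zero entropy. It follows that \eqref{eq:LSI} holds on the twisted group von Neumann algebra. For $G=\mathbb Z^d$ this recovers the result of~\cite{Yao26c} on quantum tori.
\end{remark}

\begin{remark}[Partial cubes]\label{rem:cubes}
A graph is a partial cube if it embeds isometrically in a hypercube. Wirth~\cite{Wir26} showed that these are exactly the Cayley graphs whose word-length semigroup has the sharp curvature constant $1$. It is natural to ask whether \eqref{eq:LSI} holds for all of them. It does not, even with a larger universal constant.

Let $n=2r+1$, let $K=\langle\gamma\rangle$ be cyclic of order $n$, and let $G=K*\mathbb F_r$, where $\mathbb F_r$ is free on $a_1,\ldots,a_r$. Take
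\[
 S=\{a_j,\ \gamma^{-j}a_j:1\le j\le r\}.
\]
The vertex $g\gamma^ia_j$ is adjacent to $g\gamma^i$ and to $g\gamma^{i+j}$. Each coset $gK$ thus gives a complete graph on $n$ vertices with every edge subdivided once, and these subgraphs partition the edges of the Cayley graph. Each of them is a partial cube, being isometric to the family of subsets of size $1$ or $2$ of an $n$-set.

The incidence graph between these subgraphs and their vertices is the Bass--Serre tree of a graph of groups with vertex groups $K$ and $\{e\}$, joined by $r+1$ edges. So the subgraphs are glued at single vertices in a tree pattern. Using disjoint sets of coordinates for them embeds the Cayley graph isometrically in a hypercube.

Every element of $K$ has length at most $2$. Hence $x=n^{-1/2}\sum_{k\in K}\lambda_k\ge0$ satisfies $H(x)=\log n$ and $\norm{A^{1/2}x}_2^2\le2$. The LSI constant is at least $\frac12\log n$.
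\end{remark}

\begin{remark}[Remaining cases]
We have not determined the optimal constant when a generator has order $3$. We also do not know whether \eqref{eq:LSI} holds for every group that acts freely on a CAT(0) cube complex, with the combinatorial displacement of a vertex as length. The deformation of Section~\ref{sec:coxeter} needs the reflections to lie in the group.
\end{remark}

\section{The scalar bound and cyclic estimate}\label{sec:cyclic}
It remains to prove Lemma~\ref{lem:cyclic}. As in~\cite{Yao26c}, we differentiate along the semigroup and compare resolvents. We allow the potential in that comparison to be unrelated to $x$, which removes the need for positivity. Throughout, $C=\mathbb Z$ or $C=\mathbb Z_n$ with $n\ge4$, and
\[
 K(k,l)=\inner{c(k),c(l)}=\tfrac12\bigl(\ell(k)+\ell(l)-\ell(k-l)\bigr).
\]
The triangle inequality gives $0\le K(k,l)\le\min\{\ell(k),\ell(l)\}$.

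\begin{lemma}[The scalar bound]\label{lem:scalar}
For a finitely supported $a:C\to[0,\infty)$, put $\Gamma_m=\sum_{k-l=m}K(k,l)a_ka_l$. Then
\[
 \Bigl(\sum_m\Gamma_m^2\Bigr)^{1/2}\le\sum_k\ell(k)e^{\ell(k)-1}a_k^2.
\]
\end{lemma}

\begin{proof}
For a pair $(k,l)$, write $i=\ell(k)$, $j=\ell(l)$, and $w(k,l)=ij(e^{i+j-2}-1)\ge0$. Since $\Gamma_0=\sum_k\ell(k)a_k^2$, the claim is equivalent to
\[
 \sum_{m\ne0}\Gamma_m^2\le\sum_{k,l}w(k,l)a_k^2a_l^2.
\]
Fix $m\ne0$ and consider the pairs with $k-l=m$. If $w(k,l)=0$, then $ij=0$ or $i=j=1$. In both cases $K(k,l)=0$; in the second this uses $\ell(2)=2$, which is where $n\ge4$ is needed. By Cauchy--Schwarz it suffices to show that
\[
 \sigma_m=\sum_{k-l=m,\ w(k,l)>0}\frac{K(k,l)^2}{w(k,l)}\le1.
\]

First consider the pairs with $\min\{i,j\}=1$. They have $K\le1$ and $w\ge2(e-1)$. One neighbour of $m$ is closer to $0$ than $m$ is, so
\[
 K(m+1,1)+K(m-1,-1)=1+\tfrac12\bigl(\ell(m+1)+\ell(m-1)\bigr)-\ell(m)\le1.
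\]
This covers $l=\pm1$, and the pairs with $k=\pm1$ give the same sum. Together they contribute at most $1/(e-1)<0.59$.

Now let $i,j\ge2$. Then $K^2/w\le(e^{i+j-2}-1)^{-1}$, and each value of $j$ occurs for at most two pairs. If $i=j=2$, we also have $K\le3/2$, because $\ell(m)\ge1$. So the pairs with $j=2$ contribute at most
\[
 2\max\Bigl\{\frac9{16(e^2-1)},\frac1{e^3-1}\Bigr\}<0.18.
\]
Those with $j\ge3$ contribute at most
\[
 2\sum_{j\ge3}\frac1{e^j-1}\le\frac2{(e^3-1)(1-e^{-1})}<0.17.
\]
Hence $\sigma_m<0.94$.
\end{proof}

Put $\mathcal M=\mathcal N\bar\otimes\mathcal L(C)$, and abbreviate $y\otimes\lambda_k$ to $y\lambda_k$. Let $A$ act on $\mathcal M$ through the second factor, and write $\mathcal E(x)=\inner{Ax,x}_2$. On $\mathcal H=\ell_2(C)\otimes L_2(\mathcal M)$, let $\pi_R$ be right multiplication on the second factor, and let
\[
 \pi_L(y\lambda_k)(\zeta\otimes v)=\pi(k)\zeta\otimes y\lambda_kv.
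\]
The unitary $\zeta\otimes y\lambda_l\mapsto\pi(-l)\zeta\otimes y\lambda_l$ carries $\pi_L$ to left multiplication. So $\pi_L$ extends to a normal representation of $\mathcal M$ that commutes with $\pi_R$. For a finite sum $x=\sum_kx_k\lambda_k$, set
\[
 \delta x=\sum_kc(k)\otimes x_k\lambda_k.
\]
By \eqref{eq:cyclic-cocycle}, $\delta(xy)=\pi_L(x)\delta y+\pi_R(y)\delta x$ and $\inner{\delta x,\delta y}=\inner{Ax,y}_2$. For self-adjoint $x$ and a real $C^1$ function $f$, it follows that
\begin{equation}\label{eq:chain}
 \inner{Ax,f(x)}_2=\inner{\delta x,f^{[1]}(\pi_L(x),\pi_R(x))\,\delta x},
\end{equation}
where $f^{[1]}(s,t)=\int_0^1f'((1-r)s+rt)\dd r$. For polynomials this is the Leibniz rule, and the general case follows by $C^1$ approximation; compare~\cite[Section~3]{Yao26b}.

\begin{lemma}[The resolvent bound]\label{lem:resolvent}
Let $v,v'\in\mathcal M$ be positive and invertible, with $\norm v_2,\norm{v'}_2\le\Lambda$. Put $Y=\frac12(\pi_L(v)+\pi_R(v'))$. For every finite sum $x=\sum_kx_k\lambda_k$,
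\[
 \inner{\delta x,(1+\log Y)\,\delta x}\le\norm{Ax}_2^2+\frac12\sum_k\ell(k)H(x_k)+(\Lambda-1)\mathcal E(x).
\]
\end{lemma}

\begin{proof}
All sums over $k$ and $l$ are restricted to nonzero coefficients. For $r>0$, define
\[
 z_k=e^{\ell(k)-1}\frac{|x_k|}{\norm{x_k}_2},\qquad
 \eta_k(r)=x_k(z_k+r)^{-1},\qquad
 \eta(r)=\sum_kc(k)\otimes\eta_k(r)\lambda_k.
\]
Put $\xi=\delta x$. We use the formula $\log Y=\int_0^\infty((1+r)^{-1}-(Y+r)^{-1})\dd r$ together with
\[
 \inner{\xi,(Y+r)^{-1}\xi}\ge2\operatorname{Re}\inner{\xi,\eta(r)}-r\norm{\eta(r)}^2-\inner{\eta(r),Y\eta(r)}.
\]
For $z>0$ we have
\[
 \int_0^\infty\Bigl(\frac1{1+r}-\frac2{z+r}+\frac r{(z+r)^2}\Bigr)\dd r=\log z-1.
\]
The Fourier components are orthogonal, so these three relations give
\begin{equation}\label{eq:resolvent}
 \inner{\xi,(1+\log Y)\xi}\le\sum_k\ell(k)\,\tau(|x_k|^2\log z_k)+\int_0^\infty\inner{\eta,Y\eta}\dd r.
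\end{equation}
By the choice of $z_k$, the sum on the right equals
\[
 \norm{Ax}_2^2-\mathcal E(x)+\frac12\sum_k\ell(k)H(x_k).
\]
It remains to bound the integral by $\Lambda\mathcal E(x)$.

Let $v_m\in\mathcal N$ be the Fourier coefficients of $v$. Since $\pi(k-l)c(l)=c(k)-c(k-l)$, we have $\inner{c(k),\pi(k-l)c(l)}=K(k,l)$. Therefore
\begin{align*}
 \inner{\eta,\pi_L(v)\eta}&=\sum_{k,l}K(k,l)\,\tau(\eta_k^*v_{k-l}\eta_l),\\
 \inner{\eta,\pi_R(v')\eta}&=\sum_{k,l}K(k,l)\,\tau(\eta_k^*\eta_lv'_{k-l}).
\end{align*}
Functional calculus gives
\[
 \int_0^\infty\eta_k^*\eta_k\dd r=e^{1-\ell(k)}\norm{x_k}_2\,|x_k|,\qquad
 \int_0^\infty\eta_k\eta_k^*\dd r=e^{1-\ell(k)}\norm{x_k}_2\,|x_k^*|.
\]
Both operators have $L_2$ norm $a_k^2$, where $a_k=e^{(1-\ell(k))/2}\norm{x_k}_2$. The polar decomposition of $v_m$ and Cauchy--Schwarz yield
\begin{align*}
 \Bigl|\int_0^\infty\tau(\eta_k^*v_m\eta_l)\dd r\Bigr|
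 &\le\tau\Bigl(|v_m^*|\int_0^\infty\eta_k\eta_k^*\dd r\Bigr)^{1/2}
     \tau\Bigl(|v_m|\int_0^\infty\eta_l\eta_l^*\dd r\Bigr)^{1/2}\\
 &\le\norm{v_m}_2\,a_ka_l.
\end{align*}
As $K\ge0$, Lemma~\ref{lem:scalar} now gives
\[
 \int_0^\infty\inner{\eta,\pi_L(v)\eta}\dd r\le\sum_m\norm{v_m}_2\,\Gamma_m
 \le\norm v_2\sum_k\ell(k)e^{\ell(k)-1}a_k^2=\norm v_2\,\mathcal E(x).
\]
The right action is treated in the same way, using $\int\eta_k^*\eta_k\dd r$. Substituting both bounds in \eqref{eq:resolvent} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cyclic}]
We first show that every nonzero finite sum $x$ satisfies
\begin{equation}\label{eq:pairing}
 \operatorname{Re}\Bigl\langle Ax,\,x\log\frac{|x|}{\norm x_2}\Bigr\rangle_2\le\norm{Ax}_2^2+\frac12\sum_k\ell(k)H(x_k).
\end{equation}
By homogeneity, assume that $\norm x_2=1$. For $\epsilon>0$, the function $f_\epsilon(s)=s\log(|s|+\epsilon)$ is $C^1$, and $f_\epsilon'(s)\le1+\log(|s|+\epsilon)$. Concavity of the logarithm gives
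\[
 f_\epsilon^{[1]}(s,t)\le1+\log\Bigl(\frac{|s|+|t|}2+\epsilon\Bigr).
\]
Apply \eqref{eq:chain}, with coefficient algebra $M_2(\mathcal N)$, to
\[
 \widetilde x=\begin{pmatrix}0&x\\x^*&0\end{pmatrix},\qquad\text{for which}\quad
 |\widetilde x|=\begin{pmatrix}|x^*|&0\\0&|x|\end{pmatrix}.
\]
The left and right actions of $|\widetilde x|$ preserve the two off-diagonal corners. Hence
\[
 \operatorname{Re}\inner{Ax,x\log(|x|+\epsilon)}_2
 \le\frac12\sum_{y\in\{x,x^*\}}\inner{\delta y,(1+\log Y_y)\,\delta y},
\]
where the sum has two terms and $Y_y=\frac12\bigl(\pi_L(|y^*|+\epsilon)+\pi_R(|y|+\epsilon)\bigr)$. Lemma~\ref{lem:resolvent} applies to both terms with $\Lambda=1+\epsilon$, and its bound is the same for $x$ and $x^*$. Letting $\epsilon\downarrow0$ proves \eqref{eq:pairing}.

Now consider
\[
 \mathcal F(x)=\sum_kH(x_k)+2\mathcal E(x)-H(x)
\]
along $y=P_tx=\sum_ke^{-t\ell(k)}x_k\lambda_k$, where $x\neq0$. The function $s^2\log s^2$ is $C^1$ on $\mathbb R$, so we may differentiate its trace at the self-adjoint element $\widetilde y$. This gives
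\[
 \frac{\mathrm d}{\mathrm dt}\mathcal F(P_tx)
 =-2\sum_k\ell(k)H(y_k)-4\norm{Ay}_2^2
 +4\operatorname{Re}\Bigl\langle Ay,\,y\log\frac{|y|}{\norm y_2}\Bigr\rangle_2.
\]
By \eqref{eq:pairing}, the derivative is nonpositive. As $t\to\infty$, $P_tx\to x_0\lambda_0$ in operator norm, so $\mathcal F(P_tx)\to\mathcal F(x_0\lambda_0)=0$. Therefore $\mathcal F(x)\ge0$.
\end{proof}

\begin{thebibliography}{JPPPR15}
\bibitem[BCL94]{BCL94} K. Ball, E. A. Carlen and E. H. Lieb, \emph{Sharp uniform convexity and smoothness inequalities for trace norms}, Invent. Math. 115 (1994), 463--482.
\bibitem[Bia97]{Bia97} P. Biane, \emph{Free hypercontractivity}, Comm. Math. Phys. 184 (1997), 457--474.
\bibitem[BJS88]{BJS88} M. Bo\.zejko, T. Januszkiewicz and R. J. Spatzier, \emph{Infinite Coxeter groups do not have Kazhdan's property}, J. Operator Theory 19 (1988), 63--67.
\bibitem[CL93]{CL93} E. A. Carlen and E. H. Lieb, \emph{Optimal hypercontractivity for Fermi fields and related noncommutative integration inequalities}, Comm. Math. Phys. 155 (1993), 27--46.
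\bibitem[Dye90]{Dye90} M. Dyer, \emph{Reflection subgroups of Coxeter systems}, J. Algebra 135 (1990), 57--73.
\bibitem[Gro75]{Gro75} L. Gross, \emph{Hypercontractivity and logarithmic Sobolev inequalities for the Clifford--Dirichlet form}, Duke Math. J. 42 (1975), 383--396.
\bibitem[Hum90]{Hum90} J. E. Humphreys, \emph{Reflection Groups and Coxeter Groups}, Cambridge University Press, 1990.
\bibitem[JPPP17]{JPPP17} M. Junge, C. Palazuelos, J. Parcet and M. Perrin, \emph{Hypercontractivity in group von Neumann algebras}, Mem. Amer. Math. Soc. 249 (2017).
\bibitem[JPPPR15]{JPPPR15} M. Junge, C. Palazuelos, J. Parcet, M. Perrin and \'E. Ricard, \emph{Hypercontractivity for free products}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015), 861--889.
\bibitem[OZ99]{OZ99} R. Olkiewicz and B. Zegarli\'nski, \emph{Hypercontractivity in noncommutative $L_p$ spaces}, J. Funct. Anal. 161 (1999), 246--285.
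\bibitem[PS12]{PS12} J. Peterson and T. Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems 32 (2012), 249--272.
\bibitem[PS23]{PS23} L. Paris and M. Soergel, \emph{Word problem and parabolic subgroups in Dyer groups}, Bull. Lond. Math. Soc. 55 (2023).
\bibitem[RX16]{RX16} \'E. Ricard and Q. Xu, \emph{A noncommutative martingale convexity inequality}, Ann. Probab. 44 (2016), 867--882.
\bibitem[Wir26]{Wir26} M. Wirth, \emph{Rigidity in the Lichnerowicz inequality for word-length semigroups}, arXiv:2611.27204.
\bibitem[XZ26a]{XZ26a} X. Xie and H. Zhang, \emph{Sharp log-Sobolev inequalities and quartic stability on finite cyclic groups}, arXiv:2606.02847.
\bibitem[XZ26b]{XZ26b} X. Xie and H. Zhang, \emph{Sharp hypercontractivity for free group von Neumann algebras}, arXiv:2606.03423.
\bibitem[Yao26a]{Yao26a} G. Yao, \emph{A complete solution of optimal hypercontractivity and log--Sobolev inequalities on cyclic groups $\mathbb Z_n$ for $n\ge4$}, arXiv:2605.30867.
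\bibitem[Yao26b]{Yao26b} G. Yao, \emph{Sharp logarithmic Sobolev inequalities on free groups by variational comparison}, arXiv:2609.17303.
\bibitem[Yao26c]{Yao26c} G. Yao, \emph{Sharp quantum logarithmic Sobolev inequalities via semigroup interpolation}, arXiv:2610.25180. Also listed as \emph{Sharp quantum logarithmic Sobolev inequalities via group gradings}; our comparisons refer to the version with the first title.
\end{thebibliography}
\end{document}
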